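\documentclass{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[letterpaper,hmargin=1.2in,vmargin=1.2in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\area}{area}

\title{Subexponential grid embeddings of 3-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every 3-connected planar graph with $n$ vertices is the graph of a convex 3-polytope with integer coordinates of size $2^{O(n^{1-\varepsilon})}$, where $\varepsilon>0$ is an absolute constant. All earlier bounds for general 3-polytopes were at least exponential. We prescribe one coordinate of every vertex and one slope of every face, so that planarity of the faces becomes a linear system. A well spread set of edges is made parallel to a coordinate plane, and each of them frees one parameter. A rigidity argument shows that these parameters suffice to repair rounding errors locally, without creating large denominators.
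\end{abstract}

\section{Introduction}

\paragraph{Problem Setting.}
By Steinitz' theorem, every 3-connected planar graph is the graph of a 3-polytope, and the vertices can be chosen in $\Z^3$. The quantitative Steinitz problem asks how large these integers have to be \cite[Problem~4.16]{Z}. There are two difficulties. A realization may have very small features, and its vertices cannot simply be rounded, because faces with four or more vertices have to stay planar.

\paragraph{Related Work.}
The bound $n^{O(n^3)}$ of Onn and Sturmfels~\cite{OS} was reduced to $2^{O(n^2)}$ by Richter-Gebert~\cite{RG}. Rib\'o Mor, Rote and Schulz~\cite{RRS} obtained $O(188^n)$ by lifting a barycentric embedding. Their denominators count spanning forests, and a better estimate of this number by Buchin and Schulz~\cite{BS} gives $O(148^n)$, the best published bound that we know.

Subexponential bounds have been limited to special classes. Demaine and Schulz~\cite{DS} realize stacked polytopes on a polynomial grid, and Igamberdiev and Schulz~\cite{IS} do the same for their duals. Pak and Wilson~\cite{PW} obtain subexponential bounds for certain triangulations. All these polytopes are simplicial or simple.

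\paragraph{Lower Bounds.}
The known lower bounds are polynomial. For example, a face with $n-1$ vertices forces coordinates of size $\Omega(n^{3/2})$; see~\cite{RRS}.

\paragraph{Other Dimensions.}
A polynomial grid suffices for strictly convex drawings in the plane~\cite{BR}. In dimension four, rational realizations need not exist~\cite{RG}.

\paragraph{Results.}
We show that \emph{every} 3-polytope with $n$ vertices has a realization with integer coordinates of size $2^{O(n^{1-\varepsilon})}$ (Theorem~\ref{thm:main}). Thus a sublinear number of bits per vertex suffices, and no family of 3-polytopes requires an exponential grid.

We first construct a real realization whose features are not too small, and then round it, as Demaine and Schulz do for stacked polytopes. The new part is a way of rounding that keeps all faces planar. It relies on edges that we call crosses, as in the rectangle dissections of Brooks, Smith, Stone and Tutte~\cite{BSST}.

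Several tools are borrowed. Prescribing the $x$-coordinates of a barycentric embedding by a flow goes back to Chrobak, Goodrich and Tamassia~\cite{CGT}; see also Schulz~\cite{S}. Our linear system is the $(2,2)$-rigidity system of Kalai, Nevo and Novik~\cite{KNN}, who proved that it is generically independent for planar bipartite graphs. We need statements of this kind on hypersurfaces, with crosses and with a fixed boundary. To get them we differentiate stresses, an idea familiar from Connelly's work on global rigidity~\cite{C}. The passage to integers uses a simple form of Ekedahl's sieve~\cite{E}.

\paragraph{Remark:}
The $\varepsilon$ that comes out of the proof is very small, and we have not tried to optimize it. We do not decide whether a polynomial grid always suffices.

\section{Lifting Planar Graphs}

Let $G$ be a 3-connected plane graph. Its \emph{incidence graph} $Q$ has the vertices and the faces of $G$ as \emph{nodes}, and a \emph{link} for each incident pair. The faces of $Q$ are quadrilaterals, one for each edge of $G$. We call them \emph{quads} and identify them with these edges. It is well known that the incidence graphs are exactly the simple quadrangulations with at least eight nodes in which every 4-cycle bounds a quad. In particular, two nodes have at most two common neighbors, and if they have two, they lie on a common quad.

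For a connected plane bipartite graph with node set $U$ and $e(U)\ge1$ links, Euler's formula reads
\begin{equation}\label{eq:euler}
2|U|-e(U)=\frac12\sum_{u\in U}(4-\deg u)=4+\sum_F\Bigl(\frac{|F|}2-2\Bigr),
\end{equation}
where $|F|$ is the length of the boundary walk of the face $F$.

Write $(x_v,y_v,z_v)$ for the position of a vertex $v$, and $z=a_fx+b_fy+c_f$ for the plane of a face $f$. We regard $x_v$ and $b_f$ as \emph{parameters}, and collect the other numbers in the affine functions $\ell_v(b)=z_v-y_vb$ and $\ell_f(x)=a_fx+c_f$. Then $v$ lies on the plane of $f$ exactly if
\begin{equation}\label{eq:link}
\ell_v(b_f)=\ell_f(x_v).
\end{equation}
This is one linear equation for each link. The difference of the two sides is the \emph{residual} of the link. If an edge $uv$ between faces $f,g$ has $x_u=x_v$ and $b_f=b_g$, then one of its four equations follows from the other three. Crosses will be edges of this kind.

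We need a quantitative form of Tutte's theorem~\cite{T}. Let $H$ be a 2-connected plane graph whose outer cycle is divided into three \emph{chains} by three vertices. Assume that any three vertices of an inner face can be joined to these three by disjoint paths. Draw the outer cycle as a convex polygon in which three vertices are collinear only if they belong to a common chain. Give the inner edges positive weights $\omega_e$, and put each inner vertex at the weighted barycenter of its neighbors.

Consider the spanning forests of inner edges in which each tree contains exactly one outer vertex. Choose one with probability proportional to the product of its weights, and let $\bar u$ be the outer vertex in the tree of $u$.

\begin{lem}\label{lem:forest}
The drawing is an embedding with strictly convex inner faces. For three vertices $u,v,w$ in counterclockwise order on an inner face,
\[\area(u,v,w)=\mathbb E\,[\area(\bar u,\bar v,\bar w)],\]
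and the signed area on the right is never negative. If disjoint paths from $u,v,w$ to the three distinguished vertices are stopped at their first outer vertices, then their ends do not lie on a common chain.
\end{lem}
\begin{proof}
By the all minors matrix tree theorem~\cite{Ch}, the position of $u$ is the expected position of $\bar u$. Moreover, each $3\times3$ minor of the matrix $(\Pr[\bar u=a])_{u,a}$ is the signed sum of the probabilities of the six bijections between its rows and columns. The Cauchy--Binet formula gives the identity. If $\bar u,\bar v,\bar w$ are distinct, they are reached by disjoint paths and hence are in counterclockwise order.

Suppose that the stopped paths end on one chain. Then the two outer paths, together with the face, cut off the end of the middle path from the distinguished vertices. So the middle path could not be continued, a contradiction.

The stopped paths extend to a forest, so $\area(u,v,w)>0$. Thus all inner faces are strictly convex and positively oriented. Their winding numbers add up to that of the outer polygon, so they tile it.
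\end{proof}

By the Maxwell--Cremona correspondence (see \cite[Section~2]{RRS}), the drawing has a concave \emph{lifting}. This function is affine on each inner face. Across an inner edge $e$, its gradient changes by $\omega_e$ times the edge vector turned by a right angle.

\section{The Grid Embedding}

Throughout, $n$ is the number of vertices of the original graph, and is large. We put
\[d=\lceil n^\delta\rceil,\qquad D=d^2,\qquad L=D^{18},\qquad m=D^{C+19},\qquad r=m^2,\]
where $C$ is the absolute constant of Lemma~\ref{lem:closure}. The exponents in the bounds $m^{O(1)}$ and $r^{O(1)}$ below are absolute. We fix $\delta>0$ so small that all these bounds, and also $r^8$, are less than $\sqrt n$.

\subsection{Removing Small Caps}

Let $N$ be a vertex and $S$ a face. A \emph{cap} is a disc in $Q$ that has at least one inner node and is bounded by two $N$--$S$ paths of length three. A \emph{double cap} is the union of two caps that meet exactly in one of these paths. A disc bounded by a hexagon has no chord if it has an inner node, since a chord would cut it into two quads.

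To \emph{realize} such a disc in a tetrahedron, we take the three vertices of the hexagon as the base and its three face nodes as the sides. We then cut the tetrahedron by one plane for each inner face node, without cutting the base, so that the incidences of the disc appear above the base. Suppose that the apex is a vertex of degree three of a polytope, and the base consists of its neighbors. Then these cuts do not affect the rest of the polytope, because each plane separates the apex from the base.

\begin{lem}\label{lem:cap}
There is an integer $M_0\le2^{m^{O(1)}}$ such that every double cap with at most $m$ inner nodes has a realization with all barycentric coordinates in $\frac1{M_0}\Z$.
\end{lem}
\begin{proof}
Call a prime \emph{large} if it exceeds a suitable $P=m^{O(1)}$. We first treat a single cap $(N,f,v,S,v',f')$. Given a positive integer $E\le 2^{m^{O(1)}}$, we construct a realization with $m^{O(1)}$-bit barycentric coordinates in which the coordinates belonging to $N$ are dyadic, and no denominator shares a large prime with $E$.

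Take the part of $G$ in the cap and add outer edges $Nv$ and $Nv'$. If this turns $f$ or $f'$ into a digon, that face is drawn as a segment. Put $N$ at $(1,0)$, and the vertices of $S$ from $v$ to $v'$ at $(0,i/q)$ for $i=0,\dots,q$. By Menger's theorem, Lemma~\ref{lem:forest} applies for all positive weights. Normalize the lifting to vanish at $N,v,v'$. The planes of $f$ and $f'$ are then $z=\kappa y$ and $z=\kappa'(1-x-y)$, where
\[\kappa=\sum \omega_{uw}x_w(1-y_u),\qquad \kappa'=\sum\omega_{uw}x_wy_u,\]
summed over the inner edges $uw$ with $u$ on $S$. Both numbers are positive, as the cap has no chord. The region between the triangle and the lifting realizes the cap, with barycentric coordinates
\[x,\qquad 1-x-y-z/\kappa',\qquad y-z/\kappa,\qquad z/\kappa+z/\kappa'.\]

Let $\psi$ be the total weight of the forests, and $\Delta x_e$ the difference of $x$ along $e$. Then $\psi$, $\psi\Delta x_e$, $q\psi\kappa$ and $q\psi\kappa'$ are polynomials in the weights, with integer coefficients of size $m^{O(1)}$. None of them is zero. For $\psi\Delta x_e$ this holds because faces of $G$ are non-separating, so that contracting $S$ leaves a 2-connected graph and $e$ lies on a path from $N$ to $S$. For every large prime $p\mid E$ we can therefore choose weights modulo $p$ at which none of these polynomials vanishes. They determine $x$ and the flow $\omega_e\Delta x_e$ modulo $p$.

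Direct the inner edges by increasing $x$ for some generic positive weights. A topological numbering and a sum of directed $S$--$N$ paths give an integral increasing function and an integral positive flow, both of size $O(m)$. Multiply them by a power of two exceeding $m^{O(1)}E$, arranging that the function is $0$ on $S$ and $2^k$ at $N$. By the Chinese remainder theorem we can adjust them, keeping all signs, so that modulo each $p$ they are $2^k$ times the values chosen above. (The flow is adjusted along fundamental cycles of the graph with all outer vertices identified.) Define $\omega_e$ as the flow on $e$ divided by the difference of the function. These weights have the chosen residues, and $x$ is the function divided by $2^k$. This settles the single cap.

Now let a double cap have paths through the vertices $v_0,v_1,v_2$, and let $a$ be the apex. Realize its two caps so that the large parts $E_1,E_2$ of their common denominators are coprime. Choose dyadic $\alpha,\beta,\theta\in(0,1)$ with $m^{O(1)}$ bits such that $E_1$ divides the numerators of $\alpha$ and $\theta$, and $E_2$ divides those of $\beta$ and $1-\theta$. Put
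\[a_1=v_0+\alpha(a-v_0),\qquad a_2=v_2+\beta(a-v_2),\qquad v_1=a_1+\theta(a_2-a_1).\]
Cut along the plane $Na_1a_2$ and realize the caps in the tetrahedra $Nv_0v_1a_1$ and $Nv_1v_2a_2$. A vertex of the first cap is a dyadic combination of $N$ and $v_0$, plus multiples of $a_1-v_0$ and $v_1-v_0$. So $E_1$ cancels, and likewise $E_2$. All denominators thus divide $(P!)^{m^{O(1)}}$.
\end{proof}

\begin{lem}\label{lem:reduce}
At the cost of a factor $2^{O(\sqrt n)}$ in the grid size, we may assume that $G$ has between $\sqrt n$ and $n+1$ vertices and has the following properties.
\begin{enumerate}
\item There are $O(n/m)$ quads such that every double cap with at most $m$ inner nodes contains one of them.
\item Some vertex $o$ of degree three lies on a face with at most five sides.
\end{enumerate}
\end{lem}
\begin{proof}
Take a double cap with at most $m$ inner nodes. If one of the three vertices on its hexagon has no neighbor outside, add the outer quad at that vertex to the disc. The vertex that takes its place does have a neighbor outside, so we add at most three quads. Now replace the interior by one new vertex, joined to the three face nodes of the hexagon. Every 4-cycle through the new vertex bounds a quad, because each vertex of the hexagon has an outside neighbor. So we obtain a smaller incidence graph. The step is undone geometrically by Lemma~\ref{lem:cap}, with the absorbed vertices of the hexagon at midpoints of edges.

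We work in rounds. In one round we make such replacements as long as possible, but never delete a new vertex of this round or one of the three vertices of its hexagon. All tetrahedra of a round are then spanned by vertices that survive it. Hence undoing a whole round costs a single factor $2M_0$.

After $O(m)$ rounds there is one with at most $n/m$ replacements, and we stop. Two quads at each protected vertex of that round form the set in~(1). If the number of vertices ever drops below $\sqrt n$, we stop at once and apply~\cite{RRS}.

If the graph has a triangular face, we stack a vertex $o$ on it, which is deleted from the final polytope. We add the six quads at the new triangles to the set in~(1). Otherwise~(2) follows from $\sum(4-\deg u)=8$, since a face of degree $k\ge6$ contributes at most $-k/3$ and so cancels one third for each of its vertices.
\end{proof}

For a set $W$ of nodes, let $W^+$ consist of $W$ and all nodes on paths of length at most three between two nodes of $W$.

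\begin{lem}\label{lem:short}
$|W^+|=O(|W|+n/m)$.
\end{lem}
\begin{proof}
Take a maximal family of internally disjoint paths of length two or three with ends in $W$ and inner nodes outside $W$. It forms a plane multigraph on $W$, whose edges fall into $O(|W|)$ bundles of consecutive parallel edges. A bundle has at most two paths of length two. Among five consecutive paths of length three, the first, third and fifth form a double cap. By Lemma~\ref{lem:reduce}, there can be only $O(n/m)$ double caps with disjoint interiors.

So the set $W'$ of nodes in $W$ or on the family has size $O(|W|+n/m)$. By maximality, every other node of $W^+$ has two neighbors in $W'$. There are $O(|W'|)$ such nodes, since $Q$ is planar and two nodes have at most two common neighbors.
\end{proof}

\subsection{Choosing the Crosses}

Let $o_1,o_2,o_3$ be the neighbors of $o$ in $G$, and let $S_{ij}$ be the face containing $o_i,o,o_j$. We choose the labels so that $S_{23}$ has at most five sides. These seven nodes and all nodes of degree greater than $D$ are called \emph{hubs}.

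The dual of $Q$ is planar and 4-regular. By the separator theorem~\cite{LT}, for any $k\le n$ the quads can be partitioned into connected sets of size at most $k$, with $O(n/\sqrt k)$ links between different sets. Fix such a partition for $k=L$. We call its parts \emph{clusters}, and the links between them \emph{cut links}.

\begin{lem}\label{lem:crosses}
There is a set of $O(n/\sqrt L)$ quads, called \emph{crosses}, with these properties.
\begin{enumerate}
\item[\rm(C1)] No node of a cross is a hub or lies on a path of length at most three between two hubs.
\item[\rm(C2)] Every path of length at most seven from a cross to another cross, or to $S_{23}$, has a hub as an inner node.
\item[\rm(C3)] The clusters without a cross contain $O(n/d)$ quads in total.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W$ consist of the hubs and the nodes of degree greater than $d$. Suppose that a quad $(N,v,w,v')$ has $N\in W$, and that the other quad at the link $vw$ also meets $W$. That quad does not contain $N$, so $v\in W^+$. Only $O(|W^+|)=O(n/d)$ quads have a link within $W^+$. Every other quad avoids $W$ or is adjacent to a quad that does. By Lemma~\ref{lem:short}, only $d\cdot O(n/D)$ quads that avoid $W$ violate (C1). So all but $O(n/d)$ quads satisfy (C1) or are adjacent to one that does.

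Go through the $O(n/\sqrt L)$ clusters, and choose a cross in each whenever (C1) and (C2) allow it. Each cross, and also $S_{23}$, excludes $O(D^8)$ hub-free quads through (C2). Apart from $O(n/d)$ exceptions, a quad in a cluster without a cross is therefore excluded, or adjacent to an excluded quad, or has a cut link. This gives (C3).
\end{proof}

We \emph{mark} the following edges of $G$: those at $o$, those of $S_{23}$, the two quads at each cut link, and all quads at each node reachable from a cross by a hub-free path of length at most seven. There are $O(n/D)$ marked edges.

\begin{lem}\label{lem:skeleton}
$G$ contains a subdivision of a 3-connected graph $G'$ with $O(n/D)$ edges, such that every marked edge is an unsubdivided edge of $G'$.
\end{lem}
\begin{proof}
Call an edge removable if deleting it, suppressing vertices of degree two and merging parallel edges leaves a 3-connected graph. Holton, Jackson, Saito and Wormald~\cite{HJSW} proved that a 3-connected graph with $k\ge5$ vertices has at most $(4k-5)/3$ non-removable edges. So it has at least $k/6$ removable ones. While $k$ exceeds a large multiple of $n/D$, one of them is unmarked and has no end of degree three on a marked edge. Remove it, keep marked edges when merging, and repeat.
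\end{proof}

Let $Q'$ be the incidence graph of $G'$. A face of $G'$ counts as a hub if it contains a hub face of $G$. By the choice of the marks, a path in $Q'$ of length at most seven that starts at a cross and has no inner hub comes from such a path in $Q$. So (C1) and (C2) hold in $Q'$ as well. We call $(o_1,S_{12},o,S_{13})$ the \emph{root} quad.

\begin{lem}\label{lem:orient}
In both $Q$ and $Q'$, the links outside the root quad can be oriented so that the root nodes have outdegree $0$, all other nodes have outdegree $2$, each cross is a directed cycle, and $S_{23}$ points to $o_2$.
\end{lem}
\begin{proof}
Orient the crosses and the link $S_{23}o_2$. Call the remaining non-root links free, and call the outdegree that a node still needs its demand. The total demand equals the number of free links. If the orientation cannot be completed, then by Hall's theorem some node set $U$ spans more free links than its demand. Choose $U$ minimal. It is connected, and each of its nodes has more free links in $U$ than its own demand. So only root nodes can be leaves. If $U$ contains two opposite root nodes, we add the other two; the violation persists.

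An \emph{arc} is a component of the intersection of $U$ with a cross that is not contained in $U$. Let $a$ be the number of arcs. Let $\chi=1$ if $U$ contains the root quad and $S_{23}$ but not $o_2$, and $\chi=0$ otherwise. The violation implies $2|U|-e(U)<4+a+\chi$, that is,
\begin{equation}\label{eq:hall}
\sum_F(|F|/2-2)<a+\chi,
\end{equation}
summed over the faces of the graph induced by $U$. In particular $a+\chi>0$. A cross node in $U$ has two free links in $U$. By (C1) and (C2), one of them leads to a node of demand two, which has degree at least three in $U$. Hence $|U|\ge5$, and all faces of length four are quads.

Assign each arc to the face containing its cross. If a cross has two arcs, they are opposite nodes. In that case add a third node of the cross with its two cross links, and assign one arc to each of the two resulting faces. This does not change the left side of~\eqref{eq:hall}. Now each face with an arc has length at least six, and its arcs come from different crosses.

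From one node of each arc, walk along its face in both directions, stopping at the first hub or after four steps. By (C1) this covers at least four steps, and by (C2) different arcs cover different steps. So a face with $j\ge1$ arcs has length at least $\max(6,4j)\ge2j+4$.

If $\chi=1$, one face passes through $S_{12},o,S_{23}$, and it is not a quad. These two steps and the next one are not covered, by (C2). So this face has even length at least $\max(6,4j+3)$, and hence at least $2j+6$. Summing over the faces contradicts~\eqref{eq:hall}.
\end{proof}

\subsection{The Plane Embedding and Its Lifting}

An orientation of $G'$ is \emph{bipolar} if it is acyclic with unique source $o_1$ and unique sink $o$. Each face is then bounded by two directed paths. Bipolar orientations correspond bijectively to orientations of $Q'$ with the outdegrees of Lemma~\ref{lem:orient}, where each face points to its source and its sink~\cite{FOR}.

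Reversing the cycle of a cross changes the four corners at that edge and no others, so it reverses just that edge. We thus have directions for the other edges of $G'$ that are bipolar for \emph{every} choice of directions on the crosses. It follows that contracting the crosses creates no directed cycle, and that every other edge lies on a directed $o_1$--$o$ path avoiding the crosses.

Choose a function $x$ on the subdivision of $G'$ that increases along the directed edges, is constant on each cross, and is otherwise injective. Extend it to $G$ by adding ears one at a time, with new values that are monotone along each ear. No ear joins the two ends of a cross, since their two common faces in $G'$ are faces of $G$. Finally replace the values of $x$ by their ranks. The outer cycle of $G-o$ consists of three chains, and $x$ increases along them from $o_1$ to $o_2$, from $o_2$ to $o_3$, and from $o_1$ to $o_3$. The first two will form the upper boundary of the drawing.

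Call the edges of the subdivision \emph{strong} and the others \emph{weak}. For each strong edge that is not a cross, send $n^{10}$ units of flow along a directed $o_1$--$o$ path of strong edges through it. For each weak edge, send one unit along a directed $o_1$--$o$ path through it. All these paths avoid the crosses. Define integers $b_f$ of size $n^{O(1)}$ on the inner faces of $G-o$, such that $b$ drops by the flow when an edge is crossed from below to above. Put $b=\Theta$ on $S_{12}$ and $S_{23}$, and $b=-\Theta$ on $S_{13}$, where $\Theta$ is a sufficiently large fixed power of $n$.

A \emph{class} is a pair of opposite nodes of a cross, or a single node outside the crosses. Its \emph{type} is vertex or face. The nodes of a class $\gamma$ share one parameter $t_\gamma$, which is their value of $x$ or $b$. We multiply every $t_\gamma$ by $4n$ and add an independent uniform random number from $\{0,\dots,n-1\}$. These are our final parameters. They have size $n^{O(1)}$.

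\begin{lem}\label{lem:real}
For every outcome, the equations~\eqref{eq:link} for the links not at $o$ have a real solution $w^*$ of size $n^{O(1)}$ with the following property. Every solution within distance $\nu=2^{-O(n\log n/d)}$ of $w^*$ gives a realization of $G$, with $o$ at the intersection of its three planes.
\end{lem}
\begin{proof}
Give the crosses weight $n^{10}$, and the other inner edges of $G-o$ weight $|\Delta b_e/\Delta x_e|$. Then $x$ is in equilibrium at the inner vertices. All weights lie between $n^{-O(1)}$ and $n^{O(1)}$. Weak edges have weight $O(n)$, and strong edges have weight $\Omega(n^9)$.

Let $y=0$ at $o_1$ and $o_3$. We describe the outer polygon by the amounts $\kappa_v\ge0$ by which its slope turns at the other outer vertices, with $\kappa_{o_2}=1$. The area of three outer vertices is linear in $\kappa$, with nonnegative coefficients. It is therefore at least its value when the polygon is a triangle. That value is at least $n^{-O(1)}$ unless the three vertices lie on a common chain.

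\emph{Areas.} Let $u,v,w$ be consecutive on an inner face, and let $X$ be the cluster of $uv$. By the marks, each of $u,v,w$, and each end of an edge of $X$, is a vertex of $G'$ or has all its edges in $X$. Delete any two vertices of $G$. A surviving one of $u,v,w$ can still reach a vertex of $G'$ along edges of $X$, and from there one of $o_1,o_2,o_3$ along strong edges. By Menger's theorem, $u,v,w$ are joined to $o_1,o_2,o_3$ by disjoint paths of such edges. Stop the paths at their first outer vertices. They split into $O(L+n/D)$ \emph{strands}, each a single edge or a part of a subdivided edge of $G'$.

We claim that the random forest contains each strand with probability at least $n^{-O(1)}$, given that it contains the previous ones. Identify the outer vertices and contract the previous strands. Let $Z_j$ be the weight of the spanning trees that miss exactly $j$ edges of the strand. Exchanging the missing edge for an edge outside the strand shows $Z_1\le n^{O(1)}Z_0$. For $j\ge2$, the part of the strand between two consecutive missing edges is attached to the rest of the tree only by weak edges. So a missing edge can be exchanged for a weak one, and $Z_j\le O(n^2\cdot n^{-8})Z_{j-1}$. This proves the claim. Lemma~\ref{lem:forest} now gives $\area(u,v,w)\ge2^{-O(n\log n/d)}$.

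\emph{The faces at $o$.} After adding a multiple of $y$, the lifting has $y$-slope $b_f$ on each inner face $f$. Let $v$ be an inner vertex of the chain of $S_{ij}$, and let $g$ be the inner face at the outer edge to the right of $v$. Along the chain, the slope $dz/dx$ drops at $v$ by $\pm b_g\kappa_v+F_v$, with the plus sign on the upper chains. Here $F_v$ is the sum, over the inner edges $vu$, of $\omega_{vu}$ times the distance in $y$-direction from $u$ to the line of the outer edge to the left of $v$. So the lifted chain lies in a plane of $y$-slope $b_{S_{ij}}$ exactly if
\[\kappa_v=F_v/|b_{S_{ij}}-b_g|\]
for all its inner vertices. Each $F_v$ is a linear form in $\kappa$, with nonnegative coefficients of size $n^{O(1)}$ that do not depend on $\Theta$. For large $\Theta$ the system is a contraction, and it has a solution with $0\le\kappa_v\le1$. This defines $w^*$. The area bound gives lower bounds $2^{-O(n\log n/d)}$ for $F_v$ and $\kappa_v$, and for the length of each cross.

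\emph{Convexity.} For a solution within distance $\nu$, the inner faces and the outer polygon therefore stay strictly convex. The surface above them stays concave with strict folds. At a cross this follows from the bound on its length, which bounds the jump of $a_f$ from below. At any other edge it follows from the prescribed jump of $b_f$.

Let $h_0$ be the affine function through the lifted points $o_1,o_2,o_3$. Since $\Theta$ is large, the plane of $S_{ij}$ is $h_0$ minus a positive multiple of the barycentric coordinate that vanishes on $o_io_j$. The three planes thus meet below an inner point of the triangle, and their maximum agrees with the concave surface on the outer polygon. The region between the two surfaces realizes $G$.
\end{proof}

\subsection{Stresses}

In this subsection the parameters $t_\gamma$ are indeterminates. We show that the obstructions to solving~\eqref{eq:link} locally are confined to a small part of the graph.

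Form a plane graph $Q^\circ$ by replacing the four links of each cross by a \emph{star}, consisting of its four nodes, a new \emph{center} and four \emph{spokes}. The other links are \emph{ordinary}. Nodes and centers are called \emph{elements}. The faces of $Q^\circ$ correspond to the quads that are not crosses.

Each class has a line $x=t_\gamma$ or $b=t_\gamma$ in the $(x,b)$-plane. Each link $\lambda$ has two classes, namely those of its ends or, for a spoke, those of its cross. Their lines meet in a point $(x_\lambda,b_\lambda)$. An \emph{assignment} gives each node $u$ an affine function $\ell_u$ on its line, and each center a constant. It \emph{satisfies} $\lambda$ if the two ends agree at $(x_\lambda,b_\lambda)$.

A \emph{dart} is a pair $(u,\lambda)$ of a node and a link at it. Its \emph{target} is the class of $\lambda$ that does not contain $u$. No link joins two crosses, and no two nodes have three common neighbors. Therefore:
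\begin{equation}\label{eq:unique}
\text{if $\lambda$ is ordinary, then $(u,\lambda)$ is the only dart from the class of $u$ with its target.}
\end{equation}

The \emph{surplus} of a set $B$ of elements is the number of unknowns minus the number of equations:
\[\pi(B)=2\cdot\#\text{nodes}+\#\text{centers}-\#\text{links within }B.\]
This function is submodular. We write $\pi(Y\mid B)=\pi(Y\cup B)-\pi(B)$.

\begin{lem}\label{lem:surplus}
A set $B$ meets $O(\pi(B))$ stars, and $O(\pi(B))$ of its elements have a neighbor outside $B$. Its nodes span $O(L\pi(B)+n/d)$ links of $Q$.
\end{lem}
\begin{proof}
Let $U$ be the set of nodes of $B$, and let $\pi_0=2|U|-e(U)$, computed in $Q$. In the orientation of Lemma~\ref{lem:orient}, each arc of $U$ has a link pointing out of $U$. So there are at most $\pi_0$ arcs. A star contributes at least $1$ to $\pi(B)-\pi_0$ if $B$ contains its four nodes or only its center. It contributes at least $-1$ if it has two arcs, and at least $0$ otherwise. Hence $\pi_0\le2\pi(B)$, and $B$ meets $O(\pi(B))$ stars.

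Apply~\eqref{eq:euler} to the components of $U$. There are $O(\pi_0)$ components, and their face walks other than quads have total length $O(\pi_0)$. This gives the second claim. It also shows that only $O(\pi_0)$ quads have a link within $U$ without being contained in $U$. A cluster with a quad contained in $U$ has one of these quads, or a cross contained in $U$, or no cross at all. The last claim follows from (C3).
\end{proof}

Let $\pp$ be a prime element of $\Z[t]$, that is, a prime number or a primitive irreducible polynomial. Let $K$ be the field of fractions of $\Z[t]/(\pp)$, and let $V$ be the set of classes whose variables occur in $\pp$. Two classes of the same type have different parameters in $K$ unless $\pp=\pm(t_\gamma-t_{\gamma'})$. We call such a $\pp$ a \emph{difference}. A polynomial is \emph{bi-affine} if it is a combination of $1,x,b,xb$.

\begin{defn}[Potential, Flex]
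A \emph{potential} on a set $X$ of faces consists of bi-affine polynomials $\Phi_F$ for $F\in X$, such that for each class, the faces in $X$ meeting it agree on its line. A link between two faces of $X$ is \emph{stressed} if their polynomials differ. A \emph{flex} is an assignment that satisfies all stressed links and vanishes on all elements of faces outside $X$.
\end{defn}

The jump of $\Phi$ across a link $\lambda$ is a multiple of $(x-x_\lambda)(b-b_\lambda)$, and its coefficient is the stress on $\lambda$. If all faces at an element belong to $X$, then the jumps around it add up to zero. Such a center cannot have exactly one stressed link. Such a node has none or at least three, unless two of its stressed links have the same point.

Fix a potential and a flex over $K$, and let $\xi,\eta$ be new indeterminates. Put $s_F=\Phi_F(\xi,\eta)$. For a vertex class $\gamma$, a node $u\in\gamma$ and a face $F\in X$ meeting $\gamma$, put
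\[T_\gamma=\frac1{\xi-t_\gamma},\qquad T'_\gamma=T_\gamma\Phi_F(t_\gamma,\eta),\qquad Y_u=T_\gamma\ell_u(\eta).\]
For face classes, exchange the roles of the two coordinates. For a function $h$ on the faces, let $[h]$ be its value on the left of a dart minus its value on the right. We define the \emph{moments}
\[\mu^k_\gamma=\sum_{(u,\lambda)\text{ with target }\gamma}[s^k]\,Y_u .\]
Only stressed darts with $\ell_u\ne0$ contribute. The denominator of $Y_u$ divides $[s^k]$, so $\mu_\gamma^k$ is a polynomial of degree at most $k+1$ in each of $\xi,\eta$. Its vanishing amounts to at most $(k+2)^2$ linear conditions on the flex.

\begin{lem}[Moment Lemma]\label{lem:moment}
\leavevmode
\begin{enumerate}
\item If $\gamma\notin V$, then $\mu^1_\gamma=0$. If also $|V|\le2$, then $\mu_\gamma^k=0$ for all $k$.
\item If $\gamma_0\in V$ and $\mu^k_{\gamma_0}=0$ for $k\le k_0$, then $\mu^k_\gamma=0$ for all $\gamma$ and all $k\le k_0$.
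\item Suppose that exactly $j$ stressed darts $(u,\lambda)$ with target $\gamma$ have $\ell_u\ne0$, and that the parameter of $u$ for one of them differs from those for all the others. Then $\mu^k_\gamma\ne0$ for some $k<2j$.
\end{enumerate}
\end{lem}
\begin{proof}
For any $h$, the jumps $[h]$ around an element add up to zero. In particular, the $k$-th moments of the classes of either type add up to zero.

Let $h$ vanish outside $X$ and depend only on $\Phi_F$ inside $X$. The flex satisfies every link across which $h$ jumps. Multiply the equation of each link by $[h]$ and by the two values $T$ of its classes, and sum. A dart $(u,\lambda)$ with target $\gamma$ contributes $[h]$ times the sum of $Y_uT_\gamma$ and a term depending only on $u$. These extra terms cancel around $u$, and the contributions of a center cancel likewise. So
\begin{equation}\label{eq:parts}
\sum_{\text{darts}}[h]\,Y_uT_\gamma=0.
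\end{equation}

We have $T'_\gamma=s_FT_\gamma-q_F$, where $q_F$ is the partial derivative of $\Phi_F$ at $(\xi,\eta)$ with respect to the coordinate of the type of $\gamma$. Let $\partial$ be a derivation of $K$, extended by $\partial\xi=\partial\eta=0$. Substitute this expression for $T'_\gamma$, or its derivative, on both sides of each dart. The terms with $q_F$ cancel around each node. Using~\eqref{eq:parts} for $h=s^{k+1}$ and for $h=s^k\partial s$, we obtain
\begin{equation}\label{eq:moments}
\sum_\gamma\mu^k_\gamma T'_\gamma=0,\qquad
\sum_\gamma\mu^k_\gamma\,\partial T'_\gamma=\sum_\gamma\mu^{k+1}_\gamma T_\gamma^2\,\partial t_\gamma .
\end{equation}
We argue by induction, starting from $\mu^0=0$.

(1) For $\gamma\notin V$, the derivation $\partial/\partial t_\gamma$ is defined on $K$. So $\mu_\gamma^{k+1}=0$ whenever the left side of the second identity vanishes, as it does for $k=0$. Let $|V|\le2$ and suppose that $\mu^k$ vanishes outside $V$. Either it vanishes everywhere, or $V=\{\gamma_0,\gamma_1\}$ and $\mu^k_{\gamma_0}=-\mu^k_{\gamma_1}\ne0$. In the latter case the first identity gives $T'_{\gamma_0}=T'_{\gamma_1}$. In both cases the left side vanishes.

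(2) Here $K$ has characteristic zero, and $\partial\pp/\partial t_{\gamma_0}\ne0$ in $K$. So for each $\gamma\ne\gamma_0$ there is a derivation with $\partial t_\gamma=1$ that kills all other variables except possibly $t_{\gamma_0}$. The second identity gives the induction step.

(3) Write $\mu_\gamma^k=\sum_sc_ss^k$, over the at most $2j$ distinct values of $s_F$ beside these darts. Each $c_s$ is a signed sum of terms $Y_u$. For a value beside the distinguished dart, the pole of its term cannot cancel, so $c_s\ne0$. Now use the Vandermonde determinant.
\end{proof}

The proof works in any connected plane graph built from nodes, ordinary links and stars. We will also apply it to such a graph other than $Q^\circ$.

Partition the quads into sets of size at most $r$, with $O(n/m)$ links between different sets. This divides the faces of $Q^\circ$ into \emph{windows}. Let $B_0$ be the set of elements that lie on faces of two windows. Then $\pi(B_0)=O(n/m)$.

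\begin{defn}[Obstacle]
Let $B\supseteq B_0$. A \emph{$(\pp,B)$-obstacle} is a nonempty set $A$ of elements outside $B$, together with a potential over $K$ on the faces meeting $A$. We require that the stressed links meeting $A$ cover $A$ and have their ends in $A\cup B$, and that those within $A$ connect $A$. Their ends in $B$ are the \emph{attachments} of $A$.
\end{defn}

An obstacle lies in one window, so it has $O(r)$ elements.

\begin{lem}\label{lem:closure}
There is an absolute constant $C\in\mathbb N$ with the following property. If each $A_i$ is a $(\pp,B\cup A_1\cup\dots\cup A_{i-1})$-obstacle, then $Y=\bigcup A_i$ has $\pi(Y\mid B)\le C$.
\end{lem}
\begin{proof}
Consider the assignments that vanish outside $Y$ and, for each $i$, satisfy the stressed links meeting $A_i$. They form a space of dimension at least $\pi(Y\mid B)$. We give $O(1)$ linear conditions that force such an assignment to be zero.

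If $|V|\le2$, we require it to vanish on the nodes of $V$. If $\pp$ is a difference, we also require it to vanish on the at most eight nodes adjacent in $Q$ to both classes.

If $|V|\ge3$, fix three classes of $V$. Only $O(1)$ of the $A_i$ have darts to all three. Indeed, $O(1)$ of them meet these classes or their stars. The others are disjoint connected sets adjacent to a node of each class, and $Q^\circ$ has no $K_{3,3}$ minor. For each of these $O(1)$ obstacles, we require that the restriction of the assignment to $A_i$ has $\mu^k=0$ for $k<18$ at one of the three classes. For every other $A_i$ this holds automatically.

Suppose that the assignment vanishes on $A_1,\dots,A_{i-1}$. Then its restriction to $A_i$ is a flex. Call a node $u\in A_i$ \emph{moving} if $\ell_u\ne0$. By parts (1) and (2) of the Moment Lemma, $\mu_\gamma^k=0$ for $k<18$ at every class with a moving node.

A moving node has at least three stressed links, with distinct points, and at most one of them is a spoke. As $\ell_u$ has at most one zero, an ordinary stressed link leads to another moving node. Now suppose that there are moving nodes. Their classes have at most two nodes each and span a planar bipartite graph. So one of these classes, say $\gamma$, meets at most seven ordinary links of this graph. Including spokes, at most nine stressed darts from moving nodes have target $\gamma$, and at least one of them is ordinary. Moving nodes of one type in different classes have different parameters. So~\eqref{eq:unique} and part (3) give a contradiction.

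Thus the assignment vanishes on the nodes of $A_i$, and hence on its centers.
\end{proof}

A difference $t_\gamma-t_{\gamma'}$ is \emph{exceptional} if one of its classes belongs to a cross and some quad meets both classes. There are $O(D)$ exceptional primes for each cross.

\begin{lem}\label{lem:two}
Let $\pp$ be non-exceptional, and let $A$ be an obstacle with no attachment in a star. Then $A$ has at least two attachments. If it has exactly two, $N$ and $S$, then one of the following holds.
\begin{enumerate}
\item Some $N$--$S$ path of length at most three in $Q$ meets $A$.
\item Every curve from $N$ to $S$ meets, in its interior, a stressed link of $A$ or a star that meets $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose not. Let $H$ be the graph of the stressed links meeting $A$.

\emph{Closing the stress.} The jumps on the links of $H$ add up to zero around each element of $A$. So they also do at a single attachment. With two attachments, their sums at $N$ and at $S$ are opposite, and therefore vanish on both lines. If $N,S$ have different types and the sums are nonzero, we cancel them by a new stressed link $NS$, drawn along a curve that violates~(2). We add this link to $H$. If $N,S$ have the same type, the sums are zero unless $\pp=\pm(t_N-t_S)$. In this \emph{special case} we cancel them through two auxiliary nodes with parameters $0$ and $1$, each joined to $N$ and $S$. These nodes are not counted in $H$.

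Add the missing parts of all stars that meet $A$, with jump zero. In the resulting plane graph the jumps add up to zero around every element. So they come from a potential $\Phi$ on all its faces.

\emph{Finding a node of degree three.} We turn $H$ into a bipartite graph $H^+$. Call a cross \emph{kept} if two opposite nodes of it belong to $H$. For a kept cross we remove the spokes and the center, and insert the whole 4-cycle. The nodes added in this way are \emph{idle} and have degree two. Any other center of $H$ has degree two, and we suppress it. The graph $H^+$ lies in $Q+NS$, and $NS$ is in no 4-cycle of it, since (1) fails.

Each idle node lies on its cross and on one other face $F$. Let $j_F$ count the idle nodes on $F$, with $j_F=0$ for the crosses. If $j_F\ge1$, then $|F|\ge6$, since the neighbors of an idle node have no third common neighbor. Also $|F|\ge4j_F$, since no link joins two crosses and the neighbors of an idle node have ordinary links in $H$. Hence
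\begin{equation}\label{eq:idle}
|F|/2-2\ge j_F .
\end{equation}
By~\eqref{eq:euler}, the sum of $4-\deg u$ over the non-idle nodes is at least $8$.

Call a node \emph{odd} if two of its links in $H$ have the same point. Then $\pp$ is a difference, and the node is adjacent to both classes. There are at most two odd nodes. This is clear if both classes are single nodes. If just one is, it has at most one such common neighbor with each node of the other, because $\pp$ is not exceptional and (1) fails. If both belong to crosses, the common neighbors are hubs by (C2), and a cross node has at most one hub neighbor by (C1).

Odd nodes contribute at most $4$ to the sum. In the special case there are no odd nodes, and $N,S$ contribute at most $6$. Every other node has degree at least three, and at least four if it lies in a kept cross. So there is a node $v$ of degree three that is not odd and lies in no kept cross. If $\pp$ is a difference, we can choose $v$ outside the classes of $V$: in the special case these are $N$ and $S$, and otherwise they contribute at most $2$.

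Say $v$ is a vertex, with neighbors $f_1,f_2,f_3$ in $H^+$ of parameters $b_1,b_2,b_3$. The faces around $v$ satisfy $\Phi_{i+1}-\Phi_i=\sigma_i(x-x_v)(b-b_i)$, cyclically, with $\sigma_i\ne0$. The restrictions of $\Phi$ to the lines form a flex. For this flex the first moment at the class of $v$ is, up to sign,
\[(\xi-x_v)\sum_i\sigma_i\Phi_i(\xi,b_i)=(\xi-x_v)^2\sigma_1\sigma_2(b_2-b_1)\ne0.\]
By part (1) of the Moment Lemma, the class of $v$ belongs to $V$. So $\pp$ is not a difference, there are no odd nodes, and we are not in the special case.

\emph{Counting.} Consider an assignment on $H$ that satisfies all its links and vanishes on $v,f_1,f_2,f_3$. Its moments at the class of $v$ vanish, so all its moments vanish by part (2). Every node has an ordinary link in $H$, so the assignment is zero by part (3) and~\eqref{eq:unique}.

The four nodes carry eight unknowns subject to three independent equations. So the solution space of $H$ has dimension at most $5$. The stresses give a linear dependence among the equations. Hence the number of unknowns of $H$ exceeds the number of equations by at most $4$.

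In passing from $H$ to $H^+$, a kept cross with $i$ idle nodes loses a center and spokes, which contribute at least $i-3$ to this excess. It gains nodes and links that contribute $2i-4$. By~\eqref{eq:euler}, the excess of $H$ is therefore at least
\[4+\sum_F(|F|/2-2-j_F)+\#\text{kept crosses}.\]
By~\eqref{eq:idle}, no cross is kept and all faces of $H^+$ are 4-cycles. Then the new link $NS$ is absent, every face of $H^+$ is a quad, and $H^+=Q$. But $H^+$ has $O(r)$ nodes, while $Q$ has at least $\sqrt n$.
\end{proof}

We can now remove the obstacles for all primes at once.

\begin{lem}\label{lem:B}
There is a set $B$ with $\pi(B)=O(D^Cn/m)$ such that, for every non-exceptional $\pp$, some set $B_\pp$ with $B_0\subseteq B_\pp\subseteq B$ has no $(\pp,B_\pp)$-obstacle.
\end{lem}
\begin{proof}
Call a set $B$ \emph{closed} if $\pi(Y\mid B)\ge1$ for all $Y\not\subseteq B$. Every set can be enlarged to a closed one without increasing $\pi$. Let $B_1$ be such an enlargement of $B_0$. For each non-exceptional $\pp$, add obstacles to $B_1$ one after another until none is left. This gives $B_\pp$, and $\pi(B_\pp\mid B_1)\le C$ by Lemma~\ref{lem:closure}.

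Given $B_i$, choose a maximal family of $(\pp,B_i)$-obstacles, for varying non-exceptional $\pp$, that are disjoint and of which no two meet the same star. By Lemma~\ref{lem:surplus}, their attachments lie in a set $W$ of size $O(\pi(B_i))$. We count the members.
\begin{itemize}
\item By planarity, $O(|W|)$ have three or more attachments.
\item At most $D|W|$ have an attachment in a star, since such elements have degree at most $D$.
\item By planarity, $O(|W|)$ have exactly two attachments and are the only member with this pair.
\item Every other member has two attachments, by Lemma~\ref{lem:two}. A second member with the same pair provides a curve that rules out alternative~(2). So alternative~(1) holds, and Lemma~\ref{lem:short} bounds the number of these members by $O(|W|+n/m)$.
\end{itemize}
Add all members to $B_i$, then all stars that meet the resulting set, and enlarge to a closed set $B_{i+1}$. By submodularity and Lemmas~\ref{lem:surplus} and~\ref{lem:closure},
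\[\pi(B_{i+1})=O(D\pi(B_i)+n/m).\]

Suppose that $B_\pp\not\subseteq B_i$. Take the first obstacle in the construction of $B_\pp$ that is not contained in $B_i$. A component of its part outside $B_i$, with respect to the stressed links, is a $(\pp,B_i)$-obstacle. By maximality it meets $B_{i+1}$. As $B_i$ is closed, submodularity gives
\[\pi(B_\pp\mid B_{i+1})\le\pi(B_\pp\mid B_i)-\pi(B_\pp\cap B_{i+1}\mid B_i)\le\pi(B_\pp\mid B_i)-1 .\]
Hence the closed set $B=B_{C+1}$ contains every $B_\pp$.
\end{proof}

\subsection{Scaling to Integrality}

We return to the random integer parameters. They are uniformly distributed in a cube of side $n$.

\begin{lem}\label{lem:sieve}
Let $g_1,g_2,\dots\in\Z[t]$ have no common factor. Suppose that they involve $O(r)$ variables and have degree $O(r)$, and that their number and their coefficients are at most $2^{O(r^2)}$. With probability $1-O(1/r)$, their values have no common prime factor greater than $r^5$.
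\end{lem}
\begin{proof}
Let $f=g_1\ne0$. Choose a nonzero combination $g$ of the $g_i$, with integer coefficients of size $O(r)$, that shares no nonconstant factor with $f$. Choose a nonzero integer vector $v$, with entries $O(r)$, at which the top-degree parts of $f$ and $g$ do not vanish. The leading coefficient $a$ of $f(t+\tau v)$ as a polynomial in $\tau$ is then constant. The resultant of $f(t+\tau v)$ and $g(t+\tau v)$ is a nonzero polynomial in $t$ of degree $O(r^2)$, and it is constant on each line $t+\Z v$.

Except with probability $O(r^7/n)$, the resultant is nonzero and the line through $t$ has at least $r^5$ points in the cube. The resultant has $O(r^3)$ bits, and so has $a$. Every common prime factor of the values divides one of these two numbers.

Let $p>r^5$. If $p\nmid a$, then $p$ divides $f$ on a fraction $O(r^{-4})$ of such a line. If $p\mid a$, choose a $g_i$ that is nonzero modulo $p$. By the Schwartz--Zippel lemma, $p$ divides its value with probability $O(r^{-4})$. Now sum over the $O(r^3)$ relevant primes.
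\end{proof}

\begin{lem}[Correction Lemma]\label{lem:correct}
For some outcome of the parameters, there are a set $Z$ of $O(n/d)$ links of $Q$ and a positive integer $M\le2^{O(n\log n/d)}$ with the following property. For every link $\lambda\notin Z$ there are integral functions $w_\lambda=(\ell_u)_u$, with coefficients at most $M2^{O(\sqrt n)}$, whose residual is $M$ at $\lambda$ and zero at all other links.
\end{lem}
\begin{proof}
Put into $Z$ the links of the crosses and the links with both ends in the set $B$ of Lemma~\ref{lem:B}. By Lemma~\ref{lem:surplus} and the choice of $m$, these are $O(n/d)$ links. Any other link $\lambda$ lies between two faces $F_1,F_2$ of one window $X$.

\emph{A local system.} For each $F\in X$ and each of its four nodes $u$, take an unknown bi-affine polynomial $k_{F,u}$ that vanishes on the line of $u$. Thus $k_{F,u}$ is $(x-x_u)(\alpha+\beta b)$ or $(b-b_u)(\alpha+\beta x)$, with two scalar unknowns. We require that for each class, the pairs $(\alpha,\beta)$ at its nodes add up to zero. We also require that $\sum_uk_{F,u}$ is $1$ for $F=F_1$, is $-1$ for $F=F_2$, and is $0$ otherwise. Write this system as $Rk=c_\lambda$. The matrix $R$ depends only on $X$ and has $O(r)$ rows and columns.

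An integer solution of $Rk=Mc_\lambda$ gives $w_\lambda$ as follows. Put $k=0$ on the faces outside $X$. On a cross, define $k$ so that the sum around each of its nodes is zero. By the class equations, the sum over the cross is then zero too.

Consider the plane graph whose vertices are the links of $Q$, with an edge for each pair $(F,u)$ that joins the two links of $F$ at $u$. Direct this edge counterclockwise around $F$ and label it $k_{F,u}$. The labels add up to zero around every face except $F_1$ and $F_2$. Split the vertex $\lambda$ into two, one for each of its ends, and join them by an edge between $F_1$ and $F_2$ with label $\pm M$. Now all sums vanish, so the labels are differences of integral bi-affine polynomials placed on the vertices. The polynomials around a node $u$ agree on its line. Their restrictions $\ell_u$ have the required residuals, up to a common sign.

\emph{Solvability at a prime.} Let $\pp$ be non-exceptional, and let $\mathcal O$ be the localization of $\Z[t]$ at $\pp$, a discrete valuation ring. We claim that $Rk=c_\lambda$ is solvable over $\mathcal O$. By the Smith normal form, it suffices to show that for every $e\ge1$, the left kernel of $R$ over $\mathcal O/\pp^e$ annihilates $c_\lambda$.

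The rule $\langle\Phi,(x-x_0)(b-b_0)\rangle=\Phi(x_0,b_0)$ defines a unimodular pairing of bi-affine polynomials. Under this pairing, a vector in the left kernel is a potential on $X$ over $\mathcal O/\pp^e$. It annihilates $c_\lambda$ if $\Phi_{F_1}=\Phi_{F_2}$.

Suppose that these differ. Let $W$ be the component of $Q^\circ-B_\pp$ that contains an end of $\lambda$. On the faces meeting $W$, subtract $\Phi_{F_1}$, divide by the largest common power of $\pp$, and reduce modulo $\pp$. The result is a nonconstant potential over $K$, so it stresses a link meeting $W$. Then $W$ contains a $(\pp,B_\pp)$-obstacle, which is impossible. This proves the claim.

\emph{Solvability in integers.} Let $\rho$ be the rank of $R$, which is also the rank of $(R\mid c_\lambda)$. Let $\Gamma$ and $\Gamma_\lambda$ be the greatest common divisors in $\Z[t]$ of the $\rho\times\rho$ minors of these two matrices. By the claim, $\Gamma/\Gamma_\lambda$ is a product of exceptional primes. Each occurs at most $4D$ times, because the variable of a cross class appears in at most $4D$ columns of $R$, and linearly.

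Let $g_i$ be the $\rho\times\rho$ minors of $R$ divided by $\Gamma$. By the standard bound on the coefficients of factors~\cite{M}, they satisfy the assumptions of Lemma~\ref{lem:sieve}. Call the window \emph{good} if $\Gamma(t)\ne0$ and the values $g_i(t)$ have no common prime factor greater than $r^5$. This has probability $1-O(1/r)$. Fix an outcome for which the other windows have $O(n/r)$ links in total, and add these links to $Z$.

In a good window both matrices keep rank $\rho$. The order of $c_\lambda$ modulo the integer column lattice of $R$ is then the quotient of the greatest common divisors of their integer $\rho\times\rho$ minors. It therefore divides $(\Gamma/\Gamma_\lambda)(t)\cdot\gcd_ig_i(t)$. So it divides
\[M=\prod_{p\le r^5}p^{\,O(r\log n)}\cdot\prod|t_\gamma-t_{\gamma'}|^{4D},\]
where the second product runs over the exceptional primes with nonzero value. We have
\[\log M=O\bigl((r^6+D^2n/\sqrt L)\log n\bigr)=O(n\log n/d).\]
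The order itself has $O(r\log n)$ bits. For this multiple of $c_\lambda$ there is an integer solution with $r^{O(1)}$ bits \cite[Chapter~5]{Sch}, and we scale it up to $Mc_\lambda$.
\end{proof}

\subsection{Analysis of the Grid Size}

It remains to combine the real realization with the corrections.

\begin{thm}\label{thm:main}
There is a constant $\varepsilon>0$ such that every 3-polytope with $n$ vertices has a combinatorially equivalent realization with integer coordinates of size $2^{O(n^{1-\varepsilon})}$.
\end{thm}
\begin{proof}
Reduce the graph by Lemma~\ref{lem:reduce}. Take the parameters, $Z$ and $M$ from the Correction Lemma, and $w^*$ from Lemma~\ref{lem:real}. We ignore $o$ and its links. Let $\Lambda$ be a large integer.

The equations of $Z$ have at most four nonzero coefficients each, of size $n^{O(1)}$. Choose a maximal nonsingular submatrix. Round the other coordinates of $\Lambda w^*$ to multiples of its determinant, and solve for the remaining ones. By Cramer's rule, this gives an integer vector $w_0$ that satisfies the equations of $Z$ and lies within $n^{O(n/d)}$ of $\Lambda w^*$. Its residuals $\rho_\lambda$ at the other links are therefore integers of size $n^{O(n/d)}$. The integer vector
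\[w=Mw_0-\sum_{\lambda\notin Z}\rho_\lambda w_\lambda\]
satisfies all equations, and
\[\Bigl\|\frac w{M\Lambda}-w^*\Bigr\|\le\frac{2^{O(n\log n/d)}}{\Lambda}.\]

For a suitable $\Lambda=2^{O(n\log n/d)}$ this is less than $\nu$. So $w/(M\Lambda)$ realizes $G$, and so does $w$, which differs from it by a scaling of $y$ and $z$. All vertices other than $o$, and all planes, now have integer coordinates of size $2^{O(n\log n/d)}$. Scaling by the determinant of the three planes at $o$ makes $o$ integral as well, and changes only the constant in the exponent.

Undoing the reduction costs a factor $2^{O(\sqrt n)}$. Since $d\ge n^\delta$, the theorem holds for every $\varepsilon<\delta$.
\end{proof}

\section{An Example: the Trapezohedron}

The effect of crosses is easiest to see when they are packed more tightly than (C2) allows. A trapezohedron has two apexes and a zigzag cycle $v_1,v_2,\dots$ between them. The face $f_i$ contains $v_{i-1},v_i,v_{i+1}$ and one apex, according to the parity of $i$. Consider a stretch of the zigzag. Give the apexes the parameters $x=0$ and $x=E$, and the function $\ell=0$.

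For general parameters, solving~\eqref{eq:link} along the zigzag requires a division at every step, and the denominators accumulate. Now make each edge $v_{2j}v_{2j+1}$ a cross, with point $(x_j,b_j)$, and let $w_j$ be the common value of its four functions there. The two faces of this cross have the functions $w_jx/x_j$ and $w_j(E-x)/(E-x_j)$. Each of its two vertices is determined by $w_j$ and by one face of a neighboring cross. So the $w_j$ are free parameters, and all functions are integral as soon as each $w_j$ is a multiple of
\[x_j(E-x_j)(b_j-b_{j-1})(b_{j+1}-b_j).\]
This number has only four factors, however long the stretch is.

\end{document}
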